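\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Tu}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CT}{CT}

\begin{document}

\title[Weak mixing of the Pascal adic]{Weak mixing of the Pascal adic and the eigenvalues of polynomial adic transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all measurable eigenvalues of the adic transformation associated to a polynomial with positive integer coefficients, for every fully supported ergodic measure and every ordering of the edges. They are the roots of unity whose order divides a power of an explicit integer, which depends on the measure but not on the ordering. In particular, the Pascal adic is weakly mixing, as conjectured by Vershik. We also give examples which are weakly mixing for some of their fully supported ergodic measures and not for others.
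\end{abstract}

\maketitle

\section{Introduction}

In the early 1980s, Vershik introduced adic transformations as models for ergodic systems and proposed the one on the Pascal graph as a basic example, \cite{V82}. It had appeared in another form in work of Hajian, Ito, and Kakutani, \cite{HIK}. Vershik conjectured that the Pascal adic is weakly mixing. He outlined an approach in \cite{V11}, but explained in \cite{V15} that, despite the title of \cite{V11}, the conjecture remained unproved. The Pascal adic is known to be totally ergodic; see \cite{PS, MP}. Adams and Petersen studied the related question of how multiples of binomial coefficients are distributed modulo one, \cite{AP}. M\'ela and Petersen proved that the associated subshift is topologically weakly mixing, \cite{MP}, and Frick, Petersen, and Shields extended this to all orderings of the edges, \cite{FPS}. Kane proved weak mixing for certain towers over the Pascal adic, \cite{Kane}.

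Generalizing a construction of M\'ela, \cite{Mela}, Frick associated an adic transformation to every polynomial with positive integer coefficients and found its ergodic measures, \cite{Frick}. For the polynomial $a_0+a_1x$ she showed that $e^{2\pi i/(a_0a_1)}$ is an eigenvalue, \cite[Theorem 5.1]{Frick}, and she noted that her argument does not apply in higher degree. In this paper we find the full group of eigenvalues in every degree, for every fully supported ergodic measure and every ordering. The case of $1+x$ proves Vershik's conjecture. The main difficulty is to exclude eigenvalues which are not roots of unity.

Fix $p(x)=a_0+a_1x+\dots+a_dx^d$, where $d\geq1$ and all $a_i$ are positive integers. The \emph{diagram of $p$} has vertices $(n,k)$ for $n\geq0$ and $0\leq k\leq dn$, and $a_i$ edges from $(n,k)$ to $(n+1,k+i)$. The number $C(n,k)$ of paths from $(0,0)$ to $(n,k)$ is the coefficient of $x^k$ in $p^n$. We put $C(n,k)=0$ for other integers $k$. Let $X$ be the space of infinite edge paths $\gamma=\gamma_0\gamma_1\dots$ starting at $(0,0)$, and let $(n,k_n)=(n,k_n(\gamma))$ be the vertex of $\gamma$ at level $n$.

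An \emph{ordering} is an arbitrary choice of a linear order on the edges entering each vertex. Two finite paths into $(n,k)$ are compared at the last edge where they differ. List their cylinder sets in increasing order as $Y_n(k,h)$, $0\leq h<C(n,k)$, and define $h_n(\gamma)$ by $\gamma\in Y_n(k_n,h_n(\gamma))$. The \emph{adic transformation} $T$ maps $Y_n(k,h)$ onto $Y_n(k,h+1)$ whenever $h+1<C(n,k)$, changing only the first $n$ edges.

For $t>0$ let $\mu_t$ be the measure under which each edge from $(n,k)$ to $(n+1,k+i)$ is followed with probability $t^i/p(t)$. All cylinders into a given vertex have the same measure, which is exponentially small in $n$. Hence $T$ is defined and invertible almost everywhere and preserves $\mu_t$. Its orbits are the classes of eventually equal paths, whatever the ordering. The measures $\mu_t$ are ergodic, and they are all of the fully supported ergodic invariant probability measures, \cite[Theorem 4.1]{Frick}. Under $\mu_t$ the sequence $k_n$ is a random walk with mean step
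$$\alpha=tp'(t)/p(t)\in(0,d).$$
Define
$$Q=\gcd\{a_i:i\leq\alpha\}\cdot\gcd\{a_i:i\geq\alpha\}.$$

\begin{theo}\label{main}
For every $p$, every $t>0$, and every ordering, the group of eigenvalues of $(X,T,\mu_t)$ is
$$\{e^{2\pi i\theta}:\theta\in\Z[1/Q]\}.$$
In particular, $(X,T,\mu_t)$ is weakly mixing if and only if $Q=1$.
\end{theo}

Section \ref{examples} gives examples, and Section \ref{recursion} contains two lemmas on the recursion satisfied by $C(n,k)$. In Section \ref{modone} we show that if $\theta C(n,k_n)$ stays near the integers along almost every path, then $\theta$ is extremely well approximated by elements of $\Z[1/Q]$. Theorem \ref{main} is proved in Section \ref{eigen}.

\section{Examples}\label{examples}

The first example is the Pascal adic, for which $p(x)=1+x$. Here $Q=1$ for every $t$, and the same is true of the polynomials $1+x+\dots+x^d$ studied in \cite{Mela}.

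\begin{cor}
If $a_0=a_d=1$, then $(X,T,\mu_t)$ is weakly mixing for every $t>0$ and every ordering. In particular, the Pascal adic is weakly mixing for every nondegenerate Bernoulli measure.
\end{cor}

For $p(x)=a_0+a_1x$ we have $Q=a_0a_1$. The eigenvalues are the roots of unity of order dividing some power of $a_0a_1$.

In higher degree the answer can depend on the measure. For $p(x)=2+x+x^2$ we have $Q=2$ when $\alpha<1$ and $Q=1$ when $\alpha\geq1$, so the system is weakly mixing exactly when $t\geq\sqrt2$. For $p(x)=2+x+2x^2$ it is weakly mixing only when $t=1$.

\section{Solutions of the Recursion}\label{recursion}

In this section we study arrays satisfying
\begin{equation}\label{rec}
u(n+1,k)=\sum_{i=0}^d a_i\,u(n,k-i).
\end{equation}
We call $u$ a \emph{solution on} $S\subset\Z^2$ if \eqref{rec} holds whenever all $d+2$ points in it belong to $S$. Both $C(n,k)$ and the Laurent polynomials
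$$g_{n,k}=p(x)^nx^{-k}\qquad(n\geq0,\ k\in\Z)$$
satisfy \eqref{rec}, and $C(n,k)$ is the constant term $\CT(g_{n,k})$.

Write $\langle y\rangle$ for the representative of $y$ modulo $1$ in $(-1/2,1/2]$, and put $\|y\|=|\langle y\rangle|$. Let
$$\eps=\frac{1}{1+p(1)}\leq\frac13.$$
If $D$ is an integer solution on $S$ and $\|\theta D\|<\eps$ on $S$, then $\langle\theta D\rangle$ is a real solution on $S$. Indeed, the two sides of \eqref{rec} differ by an integer of absolute value less than $1$.

A Laurent polynomial $\Phi=\sum b_jx^j$ acts on arrays by $(\Phi u)(n,k)=\sum b_ju(n,k-j)$. It is \emph{primitive} if its coefficients are integers with greatest common divisor $1$. The \emph{box of radius $L$} about $v\in\Z^2$ is the set of lattice points in $v+[-L,L]^2$.

The next lemma uses a high power of a polynomial vanishing at the zeros of $y-p(x)$ on the unit torus. This idea comes from the construction of summable homoclinic points by Lind, Schmidt, and Verbitskiy, \cite{LSV}.

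\begin{lemma}\label{contract}
There are an integer $L\geq1$ and a primitive $\Phi\in\Z[x^{\pm1}]$, with nonnegative coefficients, positive constant term, and exponents in $[-L,L]$, such that every real solution $u$ on the box $S$ of radius $L$ about a point $v$ satisfies
$$|(\Phi u)(v)|\leq\tfrac12\max_S|u|.$$
\end{lemma}

\begin{proof}
Let $\Phi_1$ be $p(x)p(1/x)-1$ divided by the greatest common divisor of its coefficients. It has nonnegative coefficients and positive constant term. Regard $\ell^1(\Z^2)$ as the Banach algebra of absolutely convergent Laurent series in $x,y$, and let $I$ be the closed ideal generated by $y-p(x)$. A character of $\ell^1(\Z^2)/I$ is evaluation at a point with $|x|=|y|=1$ and $y=p(x)$. At such a point $p(x)p(1/x)=|y|^2=1$, so $\Phi_1$ vanishes. By the spectral radius formula, some positive power $\Phi$ of $\Phi_1$ has norm less than $1/2$ in the quotient. (This is trivial if the quotient is zero.) By Gauss's lemma, $\Phi$ is primitive.

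Since Laurent polynomials are dense, we can write $\Phi=G\cdot(y-p(x))+E$, where $G,E$ are Laurent polynomials in $x,y$ and $E$ has $\ell^1$ norm less than $1/2$. Let $y$ act by $(yu)(n,k)=u(n+1,k)$, so that \eqref{rec} reads $(y-p(x))u=0$. If $L$ is large compared with $d$ and the exponents of $\Phi$, $G$, and $E$, then $(\Phi u)(v)=(Eu)(v)$, and the bound follows.
\end{proof}

Fix $\Phi$ for the rest of the paper, and for $m\geq0$ define the integer solutions
$$C_m(n,k)=(\Phi^mC)(n,k)=\CT(\Phi^mg_{n,k}).$$
They satisfy
\begin{equation}\label{size}
C(n,k)\leq C_m(n,k)\leq\Phi(1)^mp(1)^n.
\end{equation}
Counting paths by the positions of $\lfloor k/d\rfloor$ steps of size $d$, we also have
\begin{equation}\label{lower}
C(n,k)\geq\binom nj\geq2^{\min(j,n-j)}\qquad\text{for }0\leq k\leq dn,\ j=\lfloor k/d\rfloor.
\end{equation}

Given a path, define the \emph{tube}
$$\Tu(n_0,n_1,W)=\{(n,k)\in\Z^2:n_0\leq n\leq n_1,\ |k-k_n|\leq W\}.$$
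The next lemma shows that a long thin tube controls a wide interval in its first row.

\begin{lemma}\label{tube}
Let $\Tu=\Tu(n_0,n_1,W)$, where $W\geq d$ is an integer.
\begin{enumerate}
\item For every real solution $u$ on $\Tu$ there is a linear functional $\ell$ on $\R[x^{\pm1}]$ with $\ell(g_v)=u(v)$ for all $v\in\Tu$.
\item Let $0\leq i_0\leq i_1\leq d$, and let $\mathbb K$ be a commutative ring in which $a_{i_0}$ and $a_{i_1}$ are units and $a_i=0$ for $i\notin[i_0,i_1]$. Then the $\mathbb K$-span of $\{g_v:v\in\Tu\}$ in $\mathbb K[x^{\pm1}]$ contains $g_{n_0,k}$ whenever
$$k_{n_1}-W-i_1(n_1-n_0)\leq k\leq k_{n_1}+W-i_0(n_1-n_0).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $I_n=[k_{n_1}-W-i_1(n_1-n),\,k_{n_1}+W-i_0(n_1-n)]$, where for part (1) we take $i_0=0$ and $i_1=d$.

(1) Here $I_n$ contains row $n$ of $\Tu$, with equality for $n=n_1$. Suppose that $u(n+1,\cdot)$ has been extended to $I_{n+1}$, and consider \eqref{rec} for $k\in I_{n+1}$. If $k_n-W+d\leq k\leq k_n+W$, it involves only points of $\Tu$ and already holds. For larger $k$, taken in increasing order, use it to define $u(n,k)$. For smaller $k$, taken in decreasing order, use it to define $u(n,k-d)$. This extends $u(n,\cdot)$ to $I_n$. After reaching $n_0$, choose $\ell$ with $\ell(g_{n_0,k})=u(n_0,k)$ for $k\in I_{n_0}$, which is possible because these polynomials are linearly independent. Then \eqref{rec} gives $\ell(g_{n,k})=u(n,k)$ for $n_0\leq n\leq n_1$ and $k\in I_n$.

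(2) Let $J_n$ be the smallest interval containing $I_n$ and $[k_n-W,k_n+W]$. We show by downward induction on $n$ that the span contains $g_{n,j}$ for all $j\in J_n$. This is clear for $n=n_1$. Let $n<n_1$, and take the $j\in J_n$ with $j>k_n+W$ in increasing order. For these, $k_{n+1}-W\leq j+i_0\leq\max I_{n+1}$, so $j+i_0\in J_{n+1}$. The identity
$$a_{i_0}g_{n,j}=g_{n+1,j+i_0}-\sum_{i>i_0}a_ig_{n,j+i_0-i}$$
shows that $g_{n,j}$ is in the span. The $j<k_n-W$ are treated in decreasing order, using $g_{n+1,j+i_1}$ and the unit $a_{i_1}$.
\end{proof}

\section{Coefficients Modulo One}\label{modone}

Fix $t>0$, write $\mu=\mu_t$, and let $\F_n$ be the $\sigma$-algebra generated by the first $n$ edges. Put
$$\eta=\min\{|i-\alpha|:i\in\{0,1,\dots,d\},\ i\neq\alpha\},$$
so that $0<\eta\leq\min(1,\alpha,d-\alpha)$. A \emph{$(B,N)$-approximation} to $\theta\in\R$ is a number $r\in\Z[1/Q]$ whose denominator is at most $p(1)^{3N}$ and for which $|\theta-r|\leq2^{-BN}$.

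\begin{theo}\label{approx}
Let $\theta\in\R$ and $\nu\in\{0,1\}$. Suppose that for almost every path, $\|\theta C_\nu(n,k_n)\|<\eps$ for all large $n$. Then for every $B\geq2$ there are infinitely many $N$ for which $\theta$ has a $(B,N)$-approximation.
\end{theo}

The proof has two parts. Proposition \ref{rigid} produces an approximation from a single tube of logarithmic width on which $\|\theta C_\nu\|<\eps$. A Borel-Cantelli argument then shows that such tubes exist. The width matters here, because that argument rests on the divergence of $\sum1/\log N$ along a geometric sequence of $N$.

\begin{prop}\label{rigid}
For every $B\geq2$ there are integers $A_1\geq2$ and $A\geq2A_1$ and a constant $K$ such that the following holds for all large $N$. Suppose that a path satisfies
\begin{enumerate}
\item[(i)] $|k_M-\alpha M|\leq d$ for some $M\in[A_1N,2A_1N]$, and
\item[(ii)] $|k_{AN}-\alpha AN|\leq\eta AN/2$.
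\end{enumerate}
If $\nu\in\{0,1\}$ and $\|\theta C_\nu\|<\eps$ on the tube $\Tu(N,(A+1)N,K\log N)$ about this path, then $\theta$ has a $(B,N)$-approximation.
\end{prop}

\begin{proof}
Write $p\Phi$ as a constant times a power of $x$ times a product of primitive irreducible polynomials in $\Z[x]$, each with positive degree, positive leading coefficient, and nonzero constant term. Let $F$ be the product of the distinct ones, and let $s=\deg F\geq1$. Then $xFp'/p$ and $xF\Phi'/\Phi$ are integer polynomials of degree at most $s$. Increasing $L$ if necessary, assume that $L\geq\max(d,s)$.

Choose $A_1=\lceil Bd/\eta\rceil$, and then an integer $A$ with
\begin{equation}\label{A}
\frac{\eta A}{4s}>3dA_1+3A_1\log p(1).
\end{equation}
Put
$$m=\lceil2\log_2N\rceil,\qquad W=(m+2)L,\qquad\Theta=\Phi^m,\qquad P=\Theta p^{2N},$$
and choose $K$ so that $K\log N\geq W+(d+1)mL$ for all $N\geq2$. Implied constants and the meaning of ``large $N$'' below depend only on $p$, $\alpha$, and $B$.

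\smallskip
\emph{Step 1: improving the error.} If $\|\theta C_j\|\leq\beta<\eps$ on the box of radius $L$ about $v$, then Lemma \ref{contract}, applied to $\langle\theta C_j\rangle$, gives $\|\theta C_{j+1}(v)\|\leq\beta/2$. For large $N$, the box of radius $mL$ about any point of $\Tu=\Tu(2N,AN,W)$ lies in the tube of the hypothesis. Iterating $m-\nu$ times, we obtain
$$\|\theta C_m\|\leq2^{\nu-m}\eps\leq N^{-2}\quad\text{on }\Tu.$$
Thus $u=\langle\theta C_m\rangle$ is a solution on $\Tu$. Let $\ell$ be a functional given by Lemma \ref{tube}(1), and let $\Lambda$ be the $\Z$-span of $\{g_v:v\in\Tu\}$. Then
\begin{equation}\label{cong}
\ell(g)\equiv\theta\CT(\Theta g)\pmod1\qquad\text{for all }g\in\Lambda.
\end{equation}

\smallskip
\emph{Step 2: $\ell$ vanishes on derivatives.} Define the linear operator $\partial g=\Theta^{-1}x(\Theta Fg)'$. Clearly $\CT(\Theta\,\partial g)=0$. We have
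\begin{equation}\label{der}
\partial g_{n,k}=\left(xF'+m\frac{xF\Phi'}{\Phi}+n\frac{xFp'}{p}-kF\right)g_{n,k}.
\end{equation}
For $(n,k)\in\Tu(2N,AN,W-L)$, the factor in parentheses is an integer polynomial of degree at most $s\leq L$ with coefficients $O(N)$. Hence $\partial g_{n,k}\in\Lambda$ and $\ell(\partial g_{n,k})=O(1/N)$. By \eqref{cong} this number is an integer, so it is zero for large $N$.

Let $\M$ be the set of elements of $p^{2N}\Z[x^{\pm1}]$ whose exponents lie in $[-\eta AN/2,\eta AN/2]$. By (ii), both $k_{AN}$ and $dAN-k_{AN}$ are at least $\eta AN/2$. So each element of $\M$ is an integer combination of the $g_{2N,k}$ with $k_{AN}-d(AN-2N)\leq k\leq k_{AN}$. Apply Lemma \ref{tube}(2) to $\Tu(2N,AN,W-L)$ with $\mathbb K=\Z[1/(a_0a_d)]$. It follows that for every $g\in\M$,
\begin{equation}\label{onM}
\ell(\partial g)=0,\qquad\text{and}\qquad\ell(g)\in\Z[1/(a_0a_d)]\ \text{ if }\CT(\Theta g)=0.
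\end{equation}

\smallskip
\emph{Step 3: $u$ is proportional to $C_m$ up to level $M$.} Let $v_0=(M,k_M)$ and $v\in\Tu(2N,M,W)$, and put
$$g=C_m(v_0)g_v-C_m(v)g_{v_0}.$$
Then $g\in\Lambda$ and $\CT(\Theta g)=0$, so $\ell(g)$ is an integer. By \eqref{size}, for large $N$,
\begin{equation}\label{small}
|\ell(g)|\leq2N^{-2}\Phi(1)^mp(1)^M\leq p(1)^{3A_1N}.
\end{equation}
We claim that $\ell(g)$ is divisible by every prime $q$ with
\begin{equation}\label{primes}
3dA_1N<q\leq\frac{\eta AN}{4s}.
\end{equation}

For large $N$, such a prime does not divide $a_0a_d$, $F(0)$, or the leading coefficient or discriminant of $F$. The exponents of $g$ and $\Theta g$ have absolute value at most $dM+2W<q$, and $\Theta g$ has no constant term. Therefore there is a $G\in\Fq[x^{\pm1}]$, with exponents in $(-q,q)$, such that $xG'=\Theta g$ modulo $q$. The ring $\Fq[x^{\pm1}]/(F)=\Fq[x]/(F)$ is a product of finite fields, so each of its elements is a $q$th power. Choose $H\in\Fq[x]$ of degree less than $s$ such that $F$ divides $U=G-H^q$. Since $(H^q)'=0$, we still have $xU'=\Theta g$. In particular, $P$ divides $U'$ in $\Fq[x^{\pm1}]$.

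Let $\rho\in\overline{\mathbb F}_q$ be a root of $F$, and let $e$ be its multiplicity as a root of $P$. Then $e\leq2dN+2mL<q$. In the Taylor expansion $U=\sum_{j\geq1}c_j(x-\rho)^j$ we have $jc_j=0$, and hence $c_j=0$, for $1\leq j\leq e$. So $U$ vanishes at $\rho$ to order at least $e+1$. The roots of $F$ are simple and include all nonzero roots of $P$. Consequently $PF$ divides $U$ in $\Fq[x^{\pm1}]$.

Lift $U/(PF)$ to an integer Laurent polynomial with the same set of exponents, and let $f_1$ be $p^{2N}$ times this lift. The exponents of $U$ lie in $[-sq,sq]$ and $q\nmid a_0a_d$, so the exponents of $f_1$ and $\partial f_1$ have absolute value at most $sq+mL+s\leq2sq$. By \eqref{der} and \eqref{primes}, all of $f_1$, $\partial f_1$, and $g$ belong to $\M$. Modulo $q$,
$$\Theta\,\partial f_1=xU'=\Theta g.$$
Since $P$ is nonzero modulo $q$, this gives $g=\partial f_1+qf_2$ for some $f_2\in\M$, and necessarily $\CT(\Theta f_2)=0$. By \eqref{onM}, $\ell(g)=q\,\ell(f_2)\in q\Z[1/(a_0a_d)]$. As $\ell(g)$ is an integer and $q\nmid a_0a_d$, the claim follows.

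By the prime number theorem, the product of the primes in \eqref{primes} is
$$\exp\left(\left(\frac{\eta A}{4s}-3dA_1+o(1)\right)N\right).$$
By \eqref{A}, this exceeds the bound in \eqref{small} for large $N$. Hence $\ell(g)=0$. In other words, $u=\kappa C_m$ on $\Tu(2N,M,W)$, where $\kappa=u(v_0)/C_m(v_0)$.

\smallskip
\emph{Step 4: the approximation.} Put $r=\theta-\kappa$. Then $rC_m=\theta C_m-u$, so
\begin{equation}\label{integer}
rC_m(v)\in\Z\qquad\text{for all }v\in\Tu(2N,M,W).
\end{equation}
Taking $v=(2N,k_{2N})$ and using \eqref{size}, we see that $r$ is rational, with denominator at most $p(1)^{3N}$ for large $N$. By (i) and \eqref{lower}, $C_m(v_0)\geq2^{\eta M/d-2}\geq2^{BN-2}$. Hence $|\theta-r|=|\kappa|\leq2^{-BN}$.

It remains to show that $r\in\Z[1/Q]$. Suppose that a prime $q$ divides the denominator of $r$ but not $Q$. Let $i_0$ and $i_1$ be the least and greatest $i$ with $q\nmid a_i$. By the definition of $Q$, they exist and satisfy $i_0\leq\alpha\leq i_1$. By \eqref{integer}, $q$ divides $\CT(\Theta g_v)$ for every $v\in\Tu(2N,M,W)$. Apply Lemma \ref{tube}(2) with $\mathbb K=\Fq$, and use (i) and $W\geq mL+d$. We find that the coefficient of $x^k$ in $P$ vanishes modulo $q$ whenever
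\begin{equation}\label{range}
2i_1N-(i_1-\alpha)M-mL\leq k\leq2i_0N+(\alpha-i_0)M+mL.
\end{equation}
Since $\Theta$ is primitive, $P$ is nonzero modulo $q$. Its least exponent $k^-$ modulo $q$ is within $mL$ of $2i_0N$, and its greatest exponent $k^+$ is within $mL$ of $2i_1N$. Recall that $\eta M\geq2dN$. If $\alpha<i_1$, then $(i_1-\alpha)M\geq2dN$, and $k^-$ satisfies \eqref{range}. If $\alpha>i_0$, then $k^+$ satisfies \eqref{range} for the same reason. If $i_0=\alpha=i_1$, both do. In each case we have a contradiction.
\end{proof}

We will use L\'evy's conditional Borel-Cantelli lemma: if $(\mathcal G_j)$ is a filtration and $H_j\in\mathcal G_{j+1}$, then infinitely many $H_j$ occur almost everywhere on the set where $\sum_j\mu(H_j\mid\mathcal G_j)=\infty$. See \cite{Durrett} for this and for the local limit theorem.

\begin{proof}[Proof of Theorem \ref{approx}]
Suppose that for some $B\geq2$ and all large $N$ there is no $(B,N)$-approximation. Take $A_1,A,K$ from Proposition \ref{rigid}. Call a point $v$ \emph{bad} if $\|\theta C_\nu(v)\|\geq\eps$. For large even $N$, let $H_N$ be the event that $(n,k_n)$ is bad for some $n\in[N,(A+1)N]$, and let
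$$E_N=\{|k_{N/2}-\alpha N/2|\leq\sqrt N\}.$$
Below, $c_1,c_2,\dots$ are positive constants independent of $N$.

For $n\geq N$ put $S_n=k_n-k_N-\alpha(n-N)$. Let $G_N$ be the event that
$$S_{A_1N}\leq-\sqrt N,\qquad S_{2A_1N}\geq\sqrt N,\qquad|S_{AN}|\leq\eta AN/4.$$
It depends only on the steps after level $N$. By the central limit theorem and the law of large numbers, $\mu(G_N)\geq c_1$ for large $N$.

Fix a sequence of steps after level $N$ for which $G_N$ occurs. For each integer $y$ with $|y-\alpha N|\leq\sqrt N$, consider a path through $(N,y)$ which continues with these steps. It satisfies (ii). It also satisfies (i), because $k_n-\alpha n$ passes from a nonpositive to a nonnegative value in steps of size at most $d$. By Proposition \ref{rigid}, its tube contains a bad point. Thus there is an integer $y'$ with $|y'-y|\leq K\log N$ such that the path from $(N,y')$ with the same steps meets a bad point by level $(A+1)N$. As $y$ varies, we obtain at least $\sqrt N/(2K\log N+1)$ different such $y'$, all with $|y'-\alpha N|\leq2\sqrt N$.

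The steps of the walk take each of the values $0,1,\dots,d$ with positive probability. So the local limit theorem gives $\mu(k_N=y'\mid\F_{N/2})\geq c_2/\sqrt N$ on $E_N$, for every integer $y'$ with $|y'-\alpha N|\leq2\sqrt N$. Since the steps after level $N$ are independent of $\F_N$, we conclude that
$$\mu(H_N\mid\F_{N/2})\geq\frac{c_3}{\log N}\,1_{E_N}.$$

Let $N_j=(2A+2)^j$, so that $H_{N_j}\in\F_{N_{j+1}/2}$. By hypothesis, almost every path lies in only finitely many $H_{N_j}$. L\'evy's lemma therefore shows that $\sum_j1_{E_{N_j}}/j$ is finite almost everywhere. By the central limit theorem, $\mu(E_{N_j})\geq c_4$ for large $j$. Choose a set $Z$ of measure greater than $1-c_4/2$ on which the sum is bounded. Integrating over $Z$ gives $\sum_j\mu(E_{N_j}\cap Z)/j<\infty$. This is impossible, since $\mu(E_{N_j}\cap Z)\geq c_4/2$ for large $j$.
\end{proof}

For the sequences studied in \cite{AP} we obtain a sharp bound.

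\begin{cor}
Let $p(x)=1+x$ and $\theta\notin\Z$. Then for almost every path, $\|\theta\binom n{k_n}\|\geq1/3$ for infinitely many $n$. The constant $1/3$ is best possible.
\end{cor}

\begin{proof}
The set of paths for which the conclusion fails is $T$-invariant. If it had positive measure, it would have full measure, and Theorem \ref{approx} with $\nu=0$, $\eps=1/3$, and $Q=1$ would give $\theta\in\Z$. The example $\theta=1/3$ shows that the constant cannot be increased.
\end{proof}

\section{Eigenvalues and Weak Mixing}\label{eigen}

In this section we prove Theorem \ref{main}. Proposition \ref{necessary} shows that every eigenvalue satisfies the hypothesis of Theorem \ref{approx}. Its proof begins with a standard approximation of eigenfunctions on towers; compare \cite{Host, BDM}. Lemma \ref{contract} then removes the dependence on the ordering. Lemma \ref{growth} provides the divisibility and growth estimates needed to finish.

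For an edge $e$, let $\omega(e)$ be the sum of $C(\text{source of }e')$ over all edges $e'<e$ entering the same vertex as $e$. Then
\begin{equation}\label{offset}
h_{n+1}(\gamma)=h_n(\gamma)+\omega(\gamma_n).
\end{equation}

\begin{prop}\label{necessary}
For any ordering, if $\lambda=e^{2\pi i\theta}$ is an eigenvalue of $(X,T,\mu)$, then $\|\theta C_1(n,k_n)\|\to0$ almost everywhere.
\end{prop}

\begin{proof}
Let $f\circ T=\lambda f$ with $|f|=1$, and put $f_n=\mathbb E(f\mid\F_n)$. If $c(n,k)$ is the average of $f$ over $Y_n(k,0)$, then $f_n=c(n,k_n)\lambda^{h_n}$. By martingale convergence, $|c(n,k_n)|\to1$ almost everywhere. For an edge $e$ from $v$ to $w$, put
$$\Delta(e)=|c(v)-\lambda^{\omega(e)}c(w)|.$$
By \eqref{offset}, $\Delta(\gamma_n)=|f_{n+1}(\gamma)-f_n(\gamma)|$, so $\sum_n\mathbb E\,\Delta(\gamma_n)^2\leq1$.

Let $\Delta_n^*$ be the maximum of $\Delta(e)$ over all edges lying on paths of length $4L$ from $(n,k_n)$. Given $\F_n$, each of these edges is followed with probability at least $\delta=(\min_it^i/p(t))^{4L}$. Hence
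$$\mathbb E\,(\Delta_n^*)^2\leq\delta^{-1}\sum_{j=n}^{n+4L-1}\mathbb E\,\Delta(\gamma_j)^2.$$
This is summable in $n$, so $\Delta_n^*\to0$ almost everywhere.

Fix a path for which $|c(n,k_n)|\to1$ and $\Delta_n^*\to0$. Let $S$ be the box of radius $L$ about $v_*=(3L,L)$, and for $v\in S$ write $v^{(n)}=v+(n,k_n)$. Each $v^{(n)}$ can be reached from $(n,k_n)$ in at most $4L$ steps, so $|c(v^{(n)})|\to1$. Every sequence of $n$ tending to infinity has a subsequence along which the limits
$$\sigma(v)=\lim c(v^{(n)}),\qquad\tau(v)=\lim c(v^{(n)})\lambda^{C(v^{(n)})}$$
exist for all $v\in S$, and along which the orders on the edges into the vertices $v^{(n)}$ are the same up to translation. These limits lie on the unit circle.

Consider an instance of \eqref{rec} inside $S$, with the point $w$ on its left side. Let $e_1<\dots<e_l$, where $l=p(1)$, be the edges into $w^{(n)}$, and let $v_1^{(n)},\dots,v_l^{(n)}$ be their sources. We have $\omega(e_1)=0$. Also $\omega(e_j)+C(v_j^{(n)})$ equals $\omega(e_{j+1})$ if $j<l$, and equals $C(w^{(n)})$ if $j=l$. Since $\Delta_n^*\to0$, it follows that
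$$\sigma(v_1)=\sigma(w),\qquad\tau(v_j)=\sigma(v_{j+1})\ \ (j<l),\qquad\tau(v_l)=\tau(w).$$
For $\zeta$ on the unit circle define
$$u_\zeta(v)=1_{\{\tau(v)=\zeta\}}-1_{\{\sigma(v)=\zeta\}}.$$
The sum $\sum_ju_\zeta(v_j)$ telescopes to $u_\zeta(w)$. So $u_\zeta$ is a solution on $S$ with values in $\{-1,0,1\}$. By Lemma \ref{contract}, the integer $(\Phi u_\zeta)(v_*)$ is zero. Along the subsequence, $\lambda^{C(v^{(n)})}$ tends to $\tau(v)/\sigma(v)=\prod_\zeta\zeta^{u_\zeta(v)}$, where only finitely many $\zeta$ contribute. Therefore
$$\lambda^{C_1(v_*^{(n)})}\to\prod_\zeta\zeta^{(\Phi u_\zeta)(v_*)}=1.$$
As the original sequence was arbitrary, $\|\theta C_1(n+3L,k_n+L)\|\to0$ almost everywhere.

Conditioned on a cylinder ending at $(3L,L)$, the process $(k_{n+3L})_{n\geq0}$ has the same law as the unconditioned process $(k_n+L)_{n\geq0}$. Hence the $T$-invariant set on which $\|\theta C_1(n,k_n)\|\to0$ has positive measure. By ergodicity it has full measure.
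\end{proof}

\begin{lemma}\label{growth}
\begin{enumerate}
\item If $|k-\alpha n|\leq\eta n/2$, then $Q^{\lfloor\eta n/(4d)\rfloor}$ divides $C(n,k)$.
\item If a path satisfies $k_n/n\to\alpha$, then $C_1(n,k_n)\to\infty$ and the ratios $C_1(n+1,k_{n+1})/C_1(n,k_n)$ are bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The number $C(n,k)$ is a sum of products $a_{j_1}\cdots a_{j_n}$ with $j_1+\dots+j_n=k$. If exactly $J$ of the indices are at most $\alpha$, then $k\geq(\alpha+\eta)(n-J)\geq(\alpha+\eta)n-dJ$. Hence $J\geq\eta n/(2d)$. By symmetry, at least $\eta n/(2d)$ of the indices are at least $\alpha$. Write $Q=Q_-Q_+$ as in its definition, and let $e=\lfloor\eta n/(4d)\rfloor$. Each product is divisible by both $Q_-^{2e}$ and $Q_+^{2e}$, and therefore by $Q^e$.

(2) The first assertion follows from \eqref{size} and \eqref{lower}. Let $a=\max_ia_i$. Each coefficient of $p'$ is at most $da$ times the corresponding coefficient of $p$. Applying $(p^n)'=np'p^{n-1}$ to $p$ and to its reversal, we get
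$$(k+1)C(n,k+1)\leq dan\,C(n,k),\qquad(dn-k+1)C(n,k-1)\leq dan\,C(n,k).$$
Since $0<\alpha<d$, this gives $C(n,k_n+j)=O(C(n,k_n))$ for each fixed $j$. By \eqref{rec} and the definition of $C_1$, we have $C_1(n+1,k_{n+1})=O(C(n,k_n))$. Finally, $C\leq C_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Almost every path satisfies $k_n/n\to\alpha$. First let $\theta\in\Z[1/Q]$. The number $\omega(\gamma_n)$ is a sum of terms $C(n,k)$ with $|k-k_n|\leq d$. By Lemma \ref{growth}(1) and \eqref{offset}, the sequence $e^{2\pi i\theta h_n(\gamma)}$ is eventually constant for almost every $\gamma$. Call its limit $f(\gamma)$. Since $h_n(T\gamma)=h_n(\gamma)+1$ for large $n$, we have $f\circ T=e^{2\pi i\theta}f$.

Conversely, let $e^{2\pi i\theta}$ be an eigenvalue. By Proposition \ref{necessary} and Lemma \ref{growth}(2), we can fix a path with $k_n/n\to\alpha$ and a constant $R\geq1$ such that the integers $D_n=C_1(n,k_n)$ satisfy
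$$\|\theta D_n\|\to0,\qquad D_n\to\infty,\qquad D_{n+1}\leq RD_n.$$
Choose an integer $b$ such that $\lfloor\eta bN/(4d)\rfloor\geq3N\log_2p(1)$ for all $N\geq1$, and then choose $B>\max(2,b\log_2p(1))$. By Proposition \ref{necessary} and Theorem \ref{approx}, $\theta$ has a $(B,N)$-approximation $r$ for arbitrarily large $N$.

Every prime in the denominator of $r$ divides $Q$ and occurs with exponent at most $3N\log_2p(1)$. So if $N$ is large, Lemma \ref{growth}(1) gives $rD_n\in\Z$ for all $n\geq bN$. Put $y_n=|\theta-r|D_n$. For large $N$ we then have
$$\|y_n\|=\|\theta D_n\|<\frac1{2R}\quad(n\geq bN),\qquad y_{bN}\leq2^{-BN}\Phi(1)p(1)^{bN}<\frac1{2R}.$$
If $n\geq bN$ and $y_n<1/(2R)$, then $y_{n+1}<1/2$, and so $y_{n+1}=\|y_{n+1}\|<1/(2R)$. By induction, $y_n$ is bounded. Since $D_n\to\infty$, we conclude that $\theta=r\in\Z[1/Q]$.

An ergodic system is weakly mixing exactly when $1$ is its only eigenvalue, and here this happens exactly when $Q=1$.
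\end{proof}

\begin{rem}
The question of weak mixing for the Euler adic, also raised in \cite{Frick}, is not settled by this argument. Step 2 of Proposition \ref{rigid} relies on the relations with small integer coefficients that come from differentiating $p^nx^{-k}$, and we know of no substitute for them among the Eulerian numbers.
\end{rem}

\end{document}
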